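\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\ge{\geqslant}
\def\le{\leqslant}
\newcommand{\Ranexp}{\mathbb{R}_{\textnormal{an},\exp}}
\DeclareMathOperator{\re}{Re}

\title{The growth threshold for integer-valued o-minimal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilkie conjectured that an $\Ranexp$-definable function of at most exponential growth which is integer-valued on the large integers is eventually an exponential polynomial. We show that this is false, and that it breaks down exactly at the growth rate $4^x$.

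If $|f(x)|=O\big(4^x\exp(x/\log^3x)\big)$, then $f(x)$ is eventually a finite sum of terms $P(x)\alpha^x$, with $P$ a polynomial and $\alpha=4\cos^2(\pi q)$, $q\in\Q$. This extends a theorem of Bhardwaj, McCulloch, Ramachandran and Woo for growth $O\big(2^{(1+10^{-5})x}\big)$. In contrast, integer-valued definable functions bounded by $4^x\exp(30x/\log x)$ can have any prescribed sequence of parities.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Call $f:\R\to\R$ \emph{integer-valued} if $f(n)\in\Z$ for all large integers $n$, and let \emph{definable} mean definable with parameters in the o-minimal structure $\Ranexp$. In analogy with P\'olya's theorem on entire functions, Wilkie \cite[Theorem 5.1]{Wilkie} proved that an integer-valued definable function of growth $O(C^x)$, with $C<2$, is eventually a polynomial. He conjectured that for arbitrary $C$ such a function is eventually a polynomial in $x$ and finitely many exponentials $\alpha^x$, with each $\alpha$ a positive algebraic integer. The strongest result towards this that we know of is due to Bhardwaj, McCulloch, Ramachandran and Woo.

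\begin{theorem}[{\cite[Theorem 1.2]{BMRW}}]\label{old}
An integer-valued definable function of growth $O\big(2^{(1+10^{-5})x}\big)$ is eventually equal to $P_1(x)+P_2(x)2^x$ for some $P_1,P_2\in\Q[X]$.
\end{theorem}

\noindent
Our first theorem carries the classification up to $4^x$, and a little past it.

\begin{theorem}\label{main}
Let $f$ be an integer-valued definable function such that
$$|f(x)|=O\big(4^x\exp(x/\log^3x)\big)\qquad\text{as } x\to\infty.$$
Then there are finitely many numbers $\alpha_j=4\cos^2(\pi q_j)$, with $q_j\in\Q\cap[0,1/2)$, and polynomials $P_j\in\Q(\alpha_j)[X]$, such that $f(x)=\sum_jP_j(x)\alpha_j^x$ for all large $x$.

In particular, the conclusion of Theorem~\ref{old} holds whenever $f(x)=o\big((\frac{3+\sqrt5}{2})^x\big)$.
\end{theorem}

\noindent
Each such $\alpha$ occurs, as one sees by summing $\beta^x$ over the conjugates $\beta$ of $\alpha$. Hence the last assertion is optimal. Our second theorem shows that the base $4$ is optimal too.

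\begin{theorem}\label{counter}
For every set $A\subseteq\N$ there is an integer-valued definable function $f$ such that
$$|f(x)|\le 4^x\exp(30x/\log x)$$
for all large $x$, and such that, for all large $n$, the integer $f(n)$ is odd if and only if $n\in A$.
\end{theorem}

\noindent
The values of an integer-valued exponential polynomial are eventually periodic modulo $2$, so Theorem~\ref{counter} disproves Wilkie's conjecture. Together, the two theorems decide the conjecture at every exponential growth rate; see Corollary~\ref{final}.

The number $4$ enters because a real interval of length $4$ has transfinite diameter $1$. Transfinite diameter is a classical tool for integer-valued entire functions, going back to Pisot and Buck (see \cite{Buck,Robinson}), and Yoshino \cite{Yoshino} used it for functions on a half-plane. Given Wilkie's approximation of definable functions by functions analytic on a half-plane, those methods make Theorem~\ref{main} unsurprising for growth $O(C^x)$ with $C<4$. They require transfinite diameter strictly less than $1$, however. To reach the endpoint, we deduce from work of Kaiser and Speissegger \cite{KS} that the dominant part of $f$ continues to a region slightly wider than a half-plane, and we show that this gain outweighs all losses. We keep the scheme of \cite{Langley,BMRW}, in which a two-parameter family of integer difference operators is shown to annihilate $f$. Our operators are built from Chebyshev polynomials and a small integer polynomial, in the spirit of the P\'olya--Carlson theorem.

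Theorem~\ref{counter} is proved by successive interpolation, as in St\"ackel's constructions of analytic functions with prescribed arithmetic behaviour. The difficulty is to keep the limit definable. We achieve this by performing the whole construction inside one convergent power series in two variables.

For earlier results on integer-valued definable functions see Jones, Thomas and Wilkie \cite{JTW}, and for variants with weaker integrality assumptions see Jones and Qiu \cite{JQ}. The conjecture considered here is distinct from Wilkie's conjecture on counting rational points.

\subsection*{Notations and conventions}
We put $\N=\{0,1,\ldots\}$ and $\omega(x)=x/\log^3x$, where $\log^kx$ means $(\log x)^k$. The shift operator is $Sf(x)=f(x+1)$, and $\Delta=S-1$. For a polynomial or power series $P$, we write $\|P\|$ for the sum of the absolute values of its coefficients. A function is analytic on a closed set if it is analytic on a neighbourhood of that set.

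The Chebyshev polynomials $T_k\in\Z[X]$ of the interval $[0,4]$ are defined by $T_k(y+2+y^{-1})=y^k+y^{-k}$. For $k\ge1$ we have
\begin{equation}\label{cheb}
T_k(X)=\sum_{j=0}^kt_{k,j}X^j,\qquad t_{k,j}=(-1)^{k-j}\frac{2k\,(k+j-1)!}{(k-j)!\,(2j)!},\qquad |t_{k,j}|\le\frac{2k^{2j}}{(2j)!}.
\end{equation}

\section{Technical preliminaries}\label{tech}

\noindent
This section prepares the proof of Theorem~\ref{main}, which is given in \S\ref{below}. The proof of Theorem~\ref{counter} in \S\ref{above} is independent of both sections. Our first lemma plays the role of \cite[Lemma 2.1]{BMRW}.

\begin{lemma}\label{propagate}
Let $f:\N\to\R$, $a\in\N$ and $0\ne Q\in\R[X]$. Let $h:\N\to\N$ be eventually nondecreasing, with $h(N)=o(N)$. Suppose that for all large $N$,
$$Q(S)^{h(N)}T_k(S)f(a)=0\qquad(N\le k\le4N).$$
Then there is $h_0$ such that $Q(S)^{h_0}T_k(S)f(a)=0$ for all large $k$.
\end{lemma}

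\begin{proof}
Let $d=\deg Q$. Choose $N_0\ge2$ such that for $N\ge N_0$ the hypothesis holds, $h$ is nondecreasing, and $dh(N)\le N/2$. Put $h_0=h(N_0)$ and $\beta_k=Q(S)^{h_0}T_k(S)f(a)$. Suppose there is a least $n\ge N_0$ with $\beta_n\ne0$. Then $n>4N_0$. Put
$$N=\lceil n/4\rceil,\qquad m=h(N)-h_0,\qquad k=n-dm.$$
Since $2N\le n\le4N$, we have $N\le k-dm\le k\le4N$. Write $Q(y+2+y^{-1})^m=\sum_{|j|\le dm}c_jy^j$, so that $c_j=c_{-j}$ and $c_{dm}\ne0$. Then $Q^mT_k=\sum_jc_jT_{k+j}$, and therefore
$$0=Q(S)^{h(N)}T_k(S)f(a)=\sum_{|j|\le dm}c_j\beta_{k+j}=c_{dm}\beta_n.$$
This is a contradiction.
\end{proof}

\subsection*{O-minimality}
Let $\F$ be the set of germs at $+\infty$ of definable functions. By o-minimality \cite{DMM94}, it is a Hardy field. Thus its members are eventually monotone, of constant sign and pairwise comparable, and they are determined by their values at large integers. We need two deeper facts.

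\begin{fact}[{\cite[Corollary 5.5]{DMM97}}]\label{convergent}
If $g\in\F$ has an asymptotic expansion $\sum_{j\ge0}c_jx^{-j}$, then $\sum_jc_jX^j$ has positive radius of convergence.
\end{fact}

\begin{fact}[{\cite{KS}}]\label{KS}
There is a subfield $\F_0$ of $\F$, closed under differentiation and containing $\R$, $x$ and $\log x$, with the following properties.
\begin{enumerate}
\item[(i)] Each $g\in\F_0$ continues analytically to a region $\{|z|>r_0,\ |\arg z|<\pi\}$ on which $g$ or $1/g$ is bounded.
\item[(ii)] Each $g\in\F$ tending to $0$ can be written as $G(e^{-\gamma_1},\ldots,e^{-\gamma_m})$. Here $G$ is a convergent real power series, the $\gamma_i\in\F$ tend to $+\infty$, and every $\gamma_i$ that is bounded by a power of $x$ lies in $\F_0$.
\end{enumerate}
\end{fact}

\noindent
In the language of \cite{KS}, $\F_0$ consists of the germs of exponential height at most $0$. Part (i) is the Continuation Corollary there with $\eta=0$, since a $(-1)$-domain contains the far part of every sector. Part (ii) comes from the description of $\F$ in \cite[\S2]{KS}, by which a germ tending to $0$ is a convergent power series in finitely many small monomials $e^{-\gamma_i}$. Each $\gamma_i$ is purely infinite, and level and exponential height agree on monomials, so a polynomially bounded $\gamma_i$ has exponential height at most $0$.

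The first fact lets us exploit the conclusion of Lemma~\ref{propagate}.

\begin{lemma}\label{binomial}
Let $g$ be definable and $a\in\N$. If $T_k(S)g(a)=0$ for all large $k$, then $g(n)=0$ for all large $n$.
\end{lemma}

\begin{proof}
The $T_k$ are orthogonal for the measure $d\mu=dt/(\pi\sqrt{t(4-t)})$ on $[0,4]$, whose $n$th moment is $\binom{2n}{n}$. So there is $V\in\R[X]$ such that $P(S)g(a)=\int PV\,d\mu$ for each $P=T_k$, and hence for every polynomial $P$. Taking $P=X^n$ gives $g(a+n)=R(n)\binom{2n}{n}$ for some $R\in\R(X)$.

Suppose $R\ne0$. The definable germ $\beta(x)=\big(g(a+x)/(4^xR(x))\big)^2$ satisfies $\beta(n)=16^{-n}\binom{2n}{n}^2$ for large $n$, and therefore
\begin{equation}\label{fe}
\frac{\beta(x+1)}{\beta(x)}=\Big(\frac{x+1/2}{x+1}\Big)^2.
\end{equation}
By Stirling's formula, $\beta$ has a nonzero asymptotic expansion in powers of $1/x$ along the integers, and hence along the reals by o-minimality. By Fact~\ref{convergent}, the expansion converges to a function $\hat\beta\ne0$ analytic at $\infty$. By uniqueness of asymptotic expansions, $\hat\beta$ satisfies \eqref{fe}. This equation continues $\hat\beta$ meromorphically to the whole plane, so $\hat\beta$ is rational. But then the orders of $\hat\beta(z+1)/\hat\beta(z)$ at the integers sum to $0$, whereas \eqref{fe} gives the sum $-2$. Hence $R=0$.
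\end{proof}

\noindent
Call a positive germ $\epsilon\in\F$ \emph{thin} if $\int^\infty\epsilon(x)\,dx/x<\infty$, and \emph{thick} otherwise. Since quotients of germs have limits in $[-\infty,\infty]$,
\begin{equation}\label{thin}
\epsilon=o(\delta)\qquad\text{whenever $\epsilon$ is thin and $\delta$ is thick.}
\end{equation}
Call a positive germ $g\in\F$ \emph{slow} if $\log g=o(\log x)$. In that case $xg'/g\to0$ by l'H\^opital's rule. So $g(x_1)\sim g(x)$ when $x_1\sim x$, and $\sqrt x\,g(x)$ eventually increases to $\infty$. By \eqref{thin}, a bounded thick germ is slow.

For nonzero $g\in\F_0$ we put $g^*=xg'/g\in\F_0$. The relation $zg'=g^*g$ persists under analytic continuation, so for large $r$ and $|\theta|<\pi$ we have
\begin{equation}\label{rotate}
g(re^{i\theta})=g(r)\exp\Big(i\int_0^\theta g^*(re^{it})\,dt\Big).
\end{equation}

\begin{lemma}\label{sector}
Let $g\in\F_0$. The following hold as $r\to\infty$, uniformly for $|\theta|\le3\pi/4$.
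\begin{enumerate}
\item[(i)] If $g(x)\to\lambda\in\R$, then $g(re^{i\theta})\to\lambda$.
\item[(ii)] If $g$ is slow, then $g(re^{i\theta})/g(r)\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume $\lambda=0$. Then the continuation of $g$ is bounded, by Fact~\ref{KS}(i). So the functions $z\mapsto g(rz)$, for large $r$, form a normal family on $\{|z|>1/2,\ |\arg z|<\pi\}$. Any limit as $r\to\infty$ vanishes on the real axis, and hence identically. Part (ii) follows from \eqref{rotate} and part (i) applied to $g^*$.
\end{proof}

\noindent
The next proposition replaces the half-plane approximation \cite[Corollary 4.8]{Wilkie}. Its point is that the gain $\delta$ in (a) is thick, while the quantities $\tau/\ell$ in (b), which will measure our losses, are thin.

\begin{proposition}\label{decomp}
Let $f\in\F$ satisfy $f=O(4^xe^{\omega(x)})$. Then there are $r_0>0$, a thick germ $\delta\le1/\log x$, and a decomposition
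$$f=4^x\,(u+v_1+\cdots+v_n+w)$$
in $\F$ with the following properties.
\begin{enumerate}
\item[(a)] The germ $u$ continues analytically to
$$\Omega=\big\{z:\ |z|\ge r_0,\ |\arg z|\le\big(\pi+\delta(|z|)\big)/2\big\},$$
and $u(z)=O(e^{2\omega(|z|)})$ there.
\item[(b)] For each $v=v_i$ there are positive germs $\ell,\tau\in\F$, with $1/\ell$ bounded, $\tau\to0$ and $\tau/\ell$ thin, such that $v$ continues analytically to
$$\Omega_\tau=\{z:\ |z|\ge r_0,\ \re z\ge|z|\tau(|z|)\},$$
and $v(z)=O\big(\exp(-\ell(|z|)\re z/3)\big)$ there.
\item[(c)] $w(x)=O(e^{2\omega(x)}x^{-x})$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Fact~\ref{KS}(ii) we can write $f=4^xe^{2\omega}G(e^{-\gamma_1},\ldots,e^{-\gamma_m})$. After rescaling the variables and subtracting a constant from each $\gamma_i$, we may assume that $G$ is analytic on the closed unit polydisc. Order the germs so that $\gamma_1\le\cdots\le\gamma_m$. Let $p\le q$ be such that $\gamma_i=o(x)$ exactly for $i\le p$, and $\gamma_i\le x\log x$ exactly for $i\le q$. Then $\gamma_1,\ldots,\gamma_q\in\F_0$. Write
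$$G=G(X_1,\ldots,X_p,0,\ldots,0)+\sum_{i>p}X_iG_i(X_1,\ldots,X_i),$$
with each $G_i$ analytic on the closed unit polydisc. Substitute $X_j=e^{-\gamma_j}$ and multiply by $e^{2\omega}$. Let $u$ be the first term, let $v_1,\ldots,v_n$ be the terms with $p<i\le q$, and let $w$ be the sum of the rest. Then (c) is clear. Below, $z=re^{i\theta}$ with $r$ large, and we use that $|\omega(z)|\le\omega(r)$.

For $j\le p$ put $\kappa_j=1-\gamma_j^*$. Since $\gamma_j$ increases and $\gamma_j/x$ decreases to $0$, we have $0<\kappa_j\le1$. Moreover $\kappa_j/x$ is the derivative of $\log(x/\gamma_j)$, so $\kappa_j$ is thick, and hence slow. Let $\delta$ be the least of the thick germs $1/\log x,\kappa_1,\ldots,\kappa_p$. For $z\in\Omega$, \eqref{rotate} and Lemma~\ref{sector}(ii) give
$$|\arg\gamma_j(z)|\le|\theta|\Big(1-\frac{\kappa_j(r)}2\Big)\le\frac{\pi+\delta(r)}2\Big(1-\frac{\delta(r)}2\Big)\le\frac\pi2.$$
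Thus $|e^{-\gamma_j}|\le1$ on $\Omega$ for all $j\le p$, which proves (a).

For $p<j\le q$ put $\ell_j=\gamma_j/x$ and $\sigma_j=|\ell_j^*|+1/\log^2x$. Both germs lie in $\F_0$. As $\ell_j$ lies between a positive constant and $\log x$, it is slow. Hence $\sigma_j\to0$, and $\sigma_j$ is slow. Also $\sigma_j/\ell_j$ is thin, because $1/\ell_j$ is bounded and monotone, so that $|\ell_j'|/\ell_j^2$ is integrable. Lemma~\ref{sector}, applied to $\ell_j^*/\sigma_j$ and to $\sigma_j$, gives $|\ell_j^*(z)|\le2\sigma_j(r)$ for $|\theta|\le\pi/2$. By \eqref{rotate} we get $|\ell_j(z)/\ell_j(r)-1|\le4\sigma_j(r)$, and so
$$\re\gamma_j(z)\ge\ell_j(r)\big(\re z-4r\sigma_j(r)\big).$$
For the term with index $i$, where $p<i\le q$, take $\ell=\ell_i$ and $\tau=8\sum_{p<j\le i}\sigma_j$. Then $\tau/\ell\le8\sum_{p<j\le i}\sigma_j/\ell_j$ is thin. On $\Omega_\tau\subseteq\Omega$ we have $\re\gamma_j\ge0$ for all $j\le i$, and
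$$\re\gamma_i(z)\ge\ell(r)\re z/2,\qquad 2\omega(r)\le\ell(r)\re z/6.$$
The last inequality holds because $\re z\ge r/\log^2r$. This proves (b).
\end{proof}

\section{Integer-valued functions up to the threshold}\label{below}

\noindent
We start with a contour integral estimate for the operator $T_k(S)$. Put
$$B_k(s)=\prod_{j=1}^k\frac{s+j}{s-j}.$$
From $|s+j|^2=|s-j|^2+4j\re s$ and $\log(1+t)\le t$, we get
\begin{equation}\label{blaschke}
\log|B_k(s)|\le2\re s\,\sum_{j=1}^k\frac{j}{|s-j|^2}.
\end{equation}

\begin{lemma}\label{contour}
Let $k\ge1$, and let $D\subseteq\{\re s\ge-k/2\}$ be a compact region with piecewise smooth boundary. Suppose that $0,\ldots,k$ are interior points of $D$, and that $\partial D$ has distance at least $1/2$ from the nonpositive integers. If $b\in\N$ and $g$ is analytic on $b+D$, then
$$\big|T_k(S)[4^xg](b)\big|\le C_0\,4^b\int_{\partial D}|B_k(s)\,g(b+s)|\,|ds|,$$
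where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
By the duplication formula,
$$W_k(s):=2k\,4^s\,\frac{\Gamma(s+k)\Gamma(s-k)}{\Gamma(2s+1)}=2\sqrt\pi\,\frac{k}{s+k}\,\frac{\Gamma(s)}{\Gamma(s+1/2)}\,B_k(s).$$
The poles of $W_k$ in $\re s>-k$ are simple and lie at $j=0,\ldots,k$. By \eqref{cheb}, the residues are $4^jt_{k,j}$. Hence
$$T_k(S)[4^xg](b)=\frac{4^b}{2\pi i}\int_{\partial D}W_k(s)\,g(b+s)\,ds.$$
On $\partial D$ we have $|k/(s+k)|\le2$. The quotient $\Gamma(s)/\Gamma(s+1/2)$ is bounded for $\re s\ge1/4$ by Stirling's formula. It equals $\cot(\pi s)\Gamma(1/2-s)/\Gamma(1-s)$, so it is also bounded by an absolute constant on the rest of $\partial D$.
\end{proof}

\subsection*{Fixing $a$ and $Q$}
For the rest of this section, let $f$ be as in Theorem~\ref{main}. Using Proposition~\ref{decomp}, write
$$f=4^xu+g,\qquad g=4^x(v_1+\cdots+v_n+w).$$
Fix an integer $a\ge r_0+1$ such that this decomposition holds on $[a,\infty)$ and $f$ takes integer values at all integers $\ge a$. Take $a$ so large that on $[a-1,\infty)$ each $\tau$ is smooth and at most $1/4$, and each $\tau$ and $\tau/\ell$ is positive and decreasing.

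By (b) and (c) there are $0<C_1<C_2<4$ with $g(x)=O(C_1^x)$. Since $[0,C_2]$ has length less than $4$, a theorem of Hilbert and Fekete \cite{Fekete} provides a nonzero polynomial in $\Z[X]$ whose maximum modulus on $[0,C_2]$ is less than $1$. Let $R$ be a power of it so high that
$$Q=X(X-4)R\quad\text{satisfies}\quad|Q|\le1/3\ \text{ on }[0,C_2].$$
For a constant $c>0$, to be chosen in Proposition~\ref{upart}, and large $N$, put
$$h=h(N)=\lfloor cN\delta(N)\rfloor.$$
Then $h$ is eventually nondecreasing, $h=o(N)$, and $\log N=o(h)$. We estimate the effect of $Q(S)^hT_k(S)$ first on $g$, and then on $4^xu$.

\begin{lemma}\label{coeff}
We have $|T_k(S)g(a)|\le\exp\big(o(k\delta(k))\big)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
By (c), $4^{a+j}w(a+j)=O(5^j/j!)$. So by \eqref{cheb} the contribution of $w$ is
$$O\Big(\sum_j\frac{(5k^2)^j}{j!^3}\Big)\le\exp\big(O(k^{2/3})\big).$$
Now let $v,\ell,\tau$ be as in (b). Apply Lemma~\ref{contour} with $b=a$, where $D$ consists of those $s$ for which $z=a+s$ and $r=|z|$ satisfy
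$$r\le k^2,\qquad\re z\ge\max\big(a-1/2,\ r\tau(r)\big).$$
The boundary consists of an arc of $r=k^2$ and two curves along which $\arg z$ is monotone in $r$. So it has length $O(k^2)$. By \eqref{blaschke}, $B_k(s)v(z)=O(1)$ on the arc and wherever $\re s\le0$.

On the rest of $\partial D$ we have $0<\re s\le\re z=r\tau(r)\le r/4$ and $|s|\ge r/2$. Hence $|s-j|^2\ge(j^2+|s|^2)/2$. Using $j/(j^2+|s|^2)\le(j|s|)^{-1/2}$ in \eqref{blaschke}, we find
$$\log|B_k(s)|\le8\re s\,\sqrt{k/|s|}\le12\,\tau(r)\sqrt{kr}.$$
Therefore
$$\log|B_k(s)v(z)|\le\tau(r)\big(12\sqrt{kr}-\ell(r)r/3\big)+O(1).$$
If $r\le\sqrt k$, the main term is at most $3k^{3/4}$. If $r\ge\sqrt k$, completing the square shows that it is at most $108k\,(\tau/\ell)(r)\le108k\,(\tau/\ell)(\sqrt k)$. The germ $(\tau/\ell)(\sqrt x)$ is thin, so both bounds are $o(k\delta(k))$ by \eqref{thin}.
\end{proof}

\begin{proposition}\label{gpart}
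For every $c>0$, we have $\max_{k\le4N}|Q(S)^hT_k(S)g(a)|\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
The series $F(z)=\sum_{j\ge0}g(a+j)z^{-j-1}$ converges for $|z|>C_1$. For every polynomial $P$, integration over a large circle gives
\begin{equation}\label{cauchy}
P(S)g(a)=\frac1{2\pi i}\oint P(z)F(z)\,dz.
\end{equation}
Put $b_j=T_j(S)g(a)$. Taking $P=T_j$ and substituting $z=y+2+y^{-1}$, we see that
$$(y-y^{-1})\,F(y+2+y^{-1})=\frac{b_0}2+\sum_{j\ge1}b_jy^{-j}$$
for large $|y|$. By Lemma~\ref{coeff}, the right side converges for $|y|>1$. So $F$ continues analytically to $\C\setminus[0,4]$, and therefore to $\C\setminus[0,C_1]$.

Let $\eta=h/(16N)\sim c\delta(N)/16$. The circle $|y|=e^\eta$ corresponds to an ellipse around $[0,4]$. Let $E$ be the part of the filled ellipse where $\re z\le C_2$. Then we may integrate over $\partial E$ in \eqref{cauchy}. For large $N$ and $k\le4N$, we have $|Q|\le1/e$ and $|T_k|\le2e^{k\eta}\le2e^{h/4}$ on $E$.

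On the vertical part of $\partial E$ we have $F=O(1)$. On the elliptical part we have $|F|\le\eta^{-1}\sum_j|b_j|e^{-j\eta}$. Recall that eventually $x\delta(x)$ increases to $\infty$ and $\delta$ decreases. So for large $N$, Lemma~\ref{coeff} gives $|b_j|\le e^{o(h)}$ for $j\le N$, and $|b_j|\le e^{j\eta/2}$ for $j>N$. Thus $|F|\le e^{o(h)}$ on $\partial E$. With $P=Q^hT_k$, the integral \eqref{cauchy} therefore has modulus at most $e^{-3h/4+o(h)}$.
\end{proof}

\begin{proposition}\label{upart}
There is $c>0$ such that $\max_{N\le k\le4N}\big|Q(S)^hT_k(S)[4^xu](a)\big|\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Let $d=\deg R$, and set
$$K=1+\log\big(4^{d+2}\|R\|\big),\qquad\vartheta=e^{-2K}/4,\qquad c=\vartheta e^{-K}/4.$$
Since $(S-4)^h[4^xu]=4^{x+h}\Delta^hu$, we have
$$\big|Q(S)^hT_k(S)[4^xu](a)\big|\le(4\|R\|)^h\max_b\big|T_k(S)[4^x\Delta^hu](b)\big|,$$
where $b$ runs over the integers in $[a+h,\,a+(d+1)h]$. Apply Lemma~\ref{contour} with
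$$D=\{s:\ \re s\ge-h-1/2,\ |s|\le\rho\},\qquad\rho=N/\delta(N).$$
This is allowed because $b+D\subseteq\{\re z\ge a-1/2\}\subseteq\Omega$. The length of $\partial D$ is $e^{o(h)}$. By the choice of $K$, it suffices to prove, uniformly in $k$ and $b$, that
\begin{equation}\label{goal}
|B_k(s)\,\Delta^hu(b+s)|\le e^{-Kh+o(h)}\qquad(s\in\partial D).
\end{equation}

By \eqref{thin} we have $\delta(N)^2\log^3N\to\infty$, so $\omega(3\rho)=o(h)$. Hence $|u(z)|\le e^{o(h)}$ for all $z\in\Omega$ with $|z|\le3\rho$.

Suppose that $s\in\partial D$ satisfies $|s|\ge\vartheta N$, and let $0\le t\le h$. Consider the disc of radius $|s|\delta(|s|)/4$ about $b+s+t$. Its points have modulus $(1+o(1))|s|$, and their arguments are at most $\pi/2+(1/4+o(1))\delta(|s|)$ in absolute value. As $\delta$ is slow, the disc lies in $\Omega$. Now $\Delta^hu(b+s)$ is an average of the derivatives $u^{(h)}(b+s+t)$ over $0\le t\le h$. So Cauchy's estimate gives
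\begin{equation}\label{diff}
|\Delta^hu(b+s)|\le\Big(\frac{4h}{|s|\,\delta(|s|)}\Big)^he^{o(h)}\qquad(|s|\ge\vartheta N).
\end{equation}
We verify \eqref{goal} on three parts of $\partial D$.

\emph{The vertical side, where $|s|\le\vartheta N$.} Here $|s-j|\le2j$ for $\vartheta N\le j\le N$. By \eqref{blaschke},
$$\log|B_k(s)|\le-\frac h2\sum_{\vartheta N\le j\le N}\frac1j=\frac h2\log\vartheta+o(h).$$
Also $|\Delta^hu(b+s)|\le2^he^{o(h)}$. Since $2\sqrt\vartheta=e^{-K}$, we obtain \eqref{goal}.

\emph{The vertical side, where $|s|\ge\vartheta N$.} Here $|B_k(s)|\le1$ and $|s|\delta(|s|)\ge\vartheta N\delta(N)$. So \eqref{goal} follows from \eqref{diff} and $4c/\vartheta=e^{-K}$.

\emph{The arc $|s|=\rho$.} Here \eqref{blaschke} gives $\log|B_k(s)|\le O(N^2/\rho)=O(h)$. Since $\sqrt x\,\delta(x)$ eventually increases, $\rho\delta(\rho)\ge\sqrt{\rho/N}\,N\delta(N)$. Thus $4h/(\rho\delta(\rho))\to0$, and \eqref{goal} again follows from \eqref{diff}.
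\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $c$ from Proposition~\ref{upart}. For large $N$ and $N\le k\le4N$, the number $Q(S)^{h(N)}T_k(S)f(a)$ is an integer. By Propositions~\ref{gpart} and~\ref{upart} it has modulus less than $1$, so it vanishes. Let $h_0$ be given by Lemma~\ref{propagate}. Lemma~\ref{binomial}, applied to the definable function $Q(S)^{h_0}f$, shows that $Q(S)^{h_0}f(n)=0$ for all large $n$.

Hence $\sum_nf(a+n)X^n\in\Z[[X]]$ is a rational function. By Fatou's lemma on such series, its reduced denominator can be taken in $1+X\Z[X]$. So for large $n$,
$$f(n)=\sum_jP_j(n)\alpha_j^n,$$
where the $\alpha_j$ are distinct nonzero algebraic integers forming a set closed under conjugation, and $0\ne P_j\in\Q(\alpha_j)[X]$.

For each $j$ there is $P\in\C[X]$ with $P(S)f(n)=\alpha_j^n$ for all large $n$. The growth condition then gives $|\alpha_j|\le4$. Moreover $\re\,(P(S)f)$ is definable, so $\cos(n\arg\alpha_j)$ eventually has constant sign. This forces $\alpha_j>0$, since otherwise these cosines have bounded partial sums and do not tend to $0$. Thus all conjugates of $\alpha_j-2$ lie in $(-2,2]$. By Kronecker's theorem, $\alpha_j=2+2\cos(2\pi q_j)=4\cos^2(\pi q_j)$ with $q_j\in\Q\cap[0,1/2)$. The definable functions $f(x)$ and $\sum_jP_j(x)\alpha_j^x$ agree at large integers, and hence for all large $x$.

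Finally, suppose that $f(x)=o\big((\frac{3+\sqrt5}2)^x\big)$. Then every $\alpha_j$ is less than $\frac{3+\sqrt5}2=4\cos^2(\pi/5)$. If $q_j$ has denominator $m$, then $4\cos^2(\pi/m)$ is a conjugate of $\alpha_j$. Hence $m\in\{3,4\}$, which means that $\alpha_j\in\{1,2\}$.
\end{proof}

\section{Integer-valued functions beyond the threshold}\label{above}

\noindent
We need two estimates for exponential sums. They are of a kind familiar from the theory of M\"untz polynomials; compare Newman's inequality \cite{Newman}. We include the short proof.

\begin{lemma}\label{muntz}
Let $2\le\lambda_1<\cdots<\lambda_m=L$ and $E(t)=\sum_{n=1}^ma_ne^{-\lambda_nt}$. Write $\|\cdot\|_\infty$ for the supremum norm on $[0,\infty)$. Then
\begin{enumerate}
\item[(i)] $\displaystyle|a_m|\prod_{n<m}\frac{L-\lambda_n}{L+\lambda_n+2}\le(2L+2)\|E\|_\infty$;
\item[(ii)] $\|E^{(J)}\|_\infty\le\rho^{J+1}e^{6mL/\rho}\,\|E\|_\infty$ for all $J\in\N$ and $\rho\ge2L$.
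\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$R(s)=\sum_n\frac{a_n}{s-\lambda_n},\qquad B(s)=\prod_n\frac{s-\lambda_n}{s+\lambda_n+2}.$$
For $\re s\le-1$ we have $R(s)=-\int_0^\infty E(t)e^{st}\,dt$, so $|R(s)|\le\|E\|_\infty$. The product $RB$ is analytic on $\re s\ge-1$ and vanishes at $\infty$, and $|B|=1$ on the line $\re s=-1$. By the maximum principle, $|RB|\le\|E\|_\infty$ on $\re s\ge-1$. Evaluating at $s=L$ gives (i).

On the circle $|s|=\rho$ we have
$$\frac1{|B(s)|}\le\Big(1+\frac{2L+2}{\rho-L}\Big)^m\le e^{6mL/\rho}.$$
So $|R|\le e^{6mL/\rho}\|E\|_\infty$ on the whole circle. Since $E^{(J)}(0)=\frac1{2\pi i}\int_{|s|=\rho}(-s)^JR(s)\,ds$, the bound in (ii) holds at $t=0$. Applying this to the translates $E(t_0+t)$, for $t_0\ge0$, gives (ii).
\end{proof}

\noindent
Let $\varphi(x)=x/\log^4x$. Fix $n_0$ such that $\varphi$ is increasing and at least $2$ on $[n_0,\infty)$. For $x\ge n_0$ put
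$$\mathbf p(x)=\big(1/\varphi(x),\ e^{-\varphi(x)}\big)\in[0,1/2]^2.$$
The key step is that $\mathbf p(N)$ can be separated from its predecessors by a polynomial whose norm is little more than $4^N$.

\begin{proposition}\label{interpolate}
For all large $N$ there is $G_N\in\R[X,Y]$ such that
$$G_N(\mathbf p(n))=0\quad(n_0\le n<N),\qquad G_N(\mathbf p(N))=1,\qquad\|G_N\|\le4^Ne^{29N/\log N}.$$
\end{proposition}

\begin{proof}
Put $M=4^Ne^{29N/\log N}$, $\lambda_n=\varphi(n)$ and $L=\lambda_N$. The vectors $\big(G(\mathbf p(n))\big)_{n_0\le n\le N}$, for $G\in\R[X,Y]$ with $\|G\|\le M$, form a convex set. By Lagrange interpolation, $0$ is an interior point of this set.

Suppose that the set does not contain $(0,\ldots,0,1)$. A separating hyperplane gives a nonzero real vector $(c_n)$ with $\sum_nc_nG(\mathbf p(n))\le c_N$ whenever $\|G\|\le M$. Since $0$ is interior, $c_N>0$, and we normalize so that $c_N=1$. Taking $G=\pm MX^jY^k$ gives
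$$\Big|\sum_nc_n\lambda_n^{-j}e^{-k\lambda_n}\Big|\le\frac1M\qquad(j,k\in\N).$$
Set
$$\rho=\sqrt{NL}=\frac N{\log^2N},\qquad J=\lceil20\rho\rceil,\qquad E(t)=\sum_{n=n_0}^Nc_n\lambda_n^{-J}e^{-\lambda_nt}.$$
Then $|E^{(j)}(k)|\le1/M$ for all $k\in\N$ and $0\le j\le J$. Since $J!\ge(J/e)^J\ge(e\rho)^J$, Lemma~\ref{muntz}(ii) gives, for large $N$,
$$\frac{\|E^{(J)}\|_\infty}{J!}\le\rho\,e^{6\rho-J}\|E\|_\infty\le\frac12\|E\|_\infty.$$
Taylor's formula at $k=\lfloor t\rfloor$ now yields $|E(t)|\le e/M+\frac12\|E\|_\infty$ for all $t\ge0$. Thus $\|E\|_\infty\le2e/M$, and Lemma~\ref{muntz}(i) gives
\begin{equation}\label{Mbound}
M\le\frac{2e(2L+2)L^J}{\Pi},\qquad\text{where}\quad\Pi=\prod_{n_0\le n<N}\frac{L-\lambda_n}{L+\lambda_n+2}.
\end{equation}

It remains to bound $\Pi$ from below. For large $N$, each factor with $n<\sqrt N$ is at least $1/2$. On $[\sqrt N,N]$ we have $x\varphi'/\varphi\ge\kappa$, where $\kappa=1-8/\log N$. So for $\sqrt N\le n<N$ we have $\log(L/\lambda_n)\ge\kappa\log(N/n)$. By concavity of $\tanh$ on $[0,\infty)$,
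$$\frac{L-\lambda_n}{L+\lambda_n}=\tanh\Big(\frac12\log\frac L{\lambda_n}\Big)\ge\kappa\tanh\Big(\frac12\log\frac Nn\Big)=\kappa\,\frac{N-n}{N+n}.$$
Since $\prod_{n=1}^{N-1}\frac{N-n}{N+n}=2\binom{2N}N^{-1}\ge4^{-N}$, we obtain
$$\Pi\ge2^{-\sqrt N}(1+2/L)^{-N}\kappa^N4^{-N}=4^{-N}e^{-(8+o(1))N/\log N}.$$
Also $L^J\le N^J=e^{(20+o(1))N/\log N}$. So \eqref{Mbound} gives $M\le4^Ne^{(28+o(1))N/\log N}$, which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Put $W(x)=4^xe^{30x/\log x}$. Choose $N_0>n_0$ such that Proposition~\ref{interpolate} applies for all $N\ge N_0$, and such that $\sum_{N\ge N_0}e^{-N/\log N}\le1/2$. For $N\ge N_0$, choose $t_N\in[0,2)$ recursively so that
\begin{equation}\label{value}
t_N+W(N)\sum_{N_0\le n<N}\frac{t_n}{W(n)}\,G_n(\mathbf p(N))
\end{equation}
is an odd integer if $N\in A$, and an even integer otherwise.

Since $\|G_N\|/W(N)\le e^{-N/\log N}$, the series
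$$G=\sum_{N\ge N_0}\frac{t_N}{W(N)}\,G_N$$
converges in the norm $\|\cdot\|$ to a real power series with $\|G\|\le1$. Thus $G$ is analytic on $(-1,1)^2$, and its restriction to $[-1/2,1/2]^2$ is definable. Hence the function
$$f(x)=W(x)\,G\big(1/\varphi(x),\,e^{-\varphi(x)}\big)\quad(x\ge N_0),\qquad f(x)=0\quad(x<N_0),$$
is definable, and $|f(x)|\le W(x)$ for $x\ge N_0$. For an integer $N\ge N_0$ we have $G_N(\mathbf p(N))=1$, and $G_n(\mathbf p(N))=0$ for all $n>N$. So $f(N)$ equals \eqref{value}, which is an integer of the required parity.
\end{proof}

\subsection*{Consequences for Wilkie's conjecture}
For $r>0$, let $(\mathrm W_r)$ be the following assertion.
\begin{quote}
If $f$ is definable and integer-valued, and $|f(x)|<e^{rx}$ for all large $x$, then $f(x)=P(x,\alpha_1^x,\ldots,\alpha_m^x)$ for all large $x$, for some positive real algebraic integers $\alpha_i$ and some polynomial $P$ with real algebraic coefficients.
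\end{quote}
Wilkie's conjecture, as recorded in \cite[Conjecture 3.5]{BMRW}, asserts this for every $r$, and moreover with $P$ over $\Q$. Algebraic coefficients must be allowed for an elementary reason. With $\alpha=(3+\sqrt5)/2$, the function $(\alpha^x-\alpha^{-x})/\sqrt5$ interpolates the Fibonacci numbers of even index, and its expression as an exponential polynomial is unique. After this adjustment, the answer is as follows.

\begin{corollary}\label{final}
The assertion $(\mathrm W_r)$ holds if and only if $r\le\log4$. For $r>\log4$ it fails even if the coefficients of $P$ may be arbitrary reals and the $\alpha_i$ arbitrary positive reals.
\end{corollary}

\begin{proof}
For $r\le\log4$, apply Theorem~\ref{main}. For $r>\log4$, let $f$ be given by Theorem~\ref{counter} with $A$ the set of squares. Then $|f(x)|<e^{rx}$ for large $x$. If $f$ had the stated form, the integers $f(n)$ would eventually satisfy a linear recurrence with constant real coefficients, and hence one with rational coefficients. By Fatou's lemma they would eventually satisfy a monic recurrence over $\Z$, and so be eventually periodic modulo $2$. But the set of squares is not eventually periodic.
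\end{proof}

\noindent
The construction uses a restricted analytic function made for the purpose, so it gives no counterexample definable in $\R_{\exp}$. We also do not determine where, between the subexponential factors $\exp(x/\log^3x)$ and $\exp(30x/\log x)$, the classification first fails.

\begin{thebibliography}{99}

\bibitem{BMRW} N. Bhardwaj, R. McCulloch, N. Ramachandran and K. Woo, \emph{Integer-valued o-minimal functions}, arXiv:2404.10737.

\bibitem{Buck} R. C. Buck, \emph{Integral valued entire functions}, Duke Math. J. \textbf{15} (1948), 879--891.

\bibitem{DMM94} L. van den Dries, A. Macintyre and D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. (2) \textbf{140} (1994), 183--205.

\bibitem{DMM97} L. van den Dries, A. Macintyre and D. Marker, \emph{Logarithmic-exponential power series}, J. London Math. Soc. (2) \textbf{56} (1997), 417--434.

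\bibitem{Fekete} M. Fekete, \emph{\"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten}, Math. Z. \textbf{17} (1923), 228--249.

\bibitem{JQ} G. Jones and S. Qiu, \emph{Integer-valued definable functions in $\Ranexp$}, Int. J. Number Theory \textbf{17} (2021); arXiv:2005.08852.

\bibitem{JTW} G. O. Jones, M. E. M. Thomas and A. J. Wilkie, \emph{Integer-valued definable functions}, Bull. London Math. Soc. \textbf{44} (2012), 1285--1291.

\bibitem{KS} T. Kaiser and P. Speissegger, \emph{Analytic continuations of $\log$-$\exp$-analytic germs}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5203--5246. Section numbers refer to arXiv:1708.04496.

\bibitem{Langley} J. K. Langley, \emph{Integer-valued analytic functions in a half-plane}, Comput. Methods Funct. Theory \textbf{7} (2007), 433--442.

\bibitem{Newman} D. J. Newman, \emph{Derivative bounds for M\"untz polynomials}, J. Approx. Theory \textbf{18} (1976), 360--362.

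\bibitem{Robinson} R. M. Robinson, \emph{Integer-valued entire functions}, Trans. Amer. Math. Soc. \textbf{153} (1971), 451--468.

\bibitem{Wilkie} A. J. Wilkie, \emph{Complex continuations of $\Ranexp$-definable unary functions with a diophantine application}, J. London Math. Soc. (2) \textbf{93} (2016), 547--566.

\bibitem{Yoshino} K. Yoshino, \emph{P\'olya's theorem for non-entire functions}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{3} (1984), 385--395.

\end{thebibliography}

\end{document}
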